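# Observable sets, spectral gaps and Schrödinger equations on closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every closed surface there are a smooth Riemannian metric and an open set from which the free Schrödinger equation is observable at time $T$ if and only if $T>T_*$, with $T_*>0$ prescribed. Thus observability at some time does not imply observability at any time, even in dimension two, the lowest dimension in which this can happen. The metric is a perturbation of the Jacobi metric of the planar harmonic oscillator. It carries ladders of quasimodes whose gaps stay bounded above and below.

## 1. Introduction

Let $(M,g)$ be a closed connected smooth Riemannian surface. We study the equation
$$
i\partial_tu=-\Delta_gu,\qquad u(0)\in L^2(M). \tag{1.1}
$$

### 1.1. Several definitions

Let $\omega\subset M$ be open.

- **(D₁)** The set $\omega$ is *observable at time $T>0$* if there is $C>0$ such that all solutions of (1.1) satisfy
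$$
\|u(0)\|_{L^2(M)}^2\le C\int_0^T\|u(t)\|^2_{L^2(\omega)}\,dt. \tag{1.2}
$$
- **(D₂)** The *minimal time* $T_*(g,\omega)\in[0,\infty]$ is the infimum of these $T$. The set is *observable at some time* if $T_*<\infty$, and *at any time* if $T_*=0$.

By duality, (1.2) is equivalent to exact controllability from $\omega$ in time $T$. Since mass is conserved, (1.2) implies the same inequality at time $T-1/(2C)$ with constant $2C$. Hence the observable times form the open interval $(T_*,\infty)$.

### 1.2. Aim and motivation

We ask whether $0<T_*<\infty$ is possible for (1.1).

In all the published results on compact Riemannian manifolds that we know, an observable set is observable at any time. This is the case under the geometric control condition [Le], on flat tori [Ja, AM], on the disk [ALM], and on negatively curved surfaces [DJN]. The resolvent method does not decide the question. A uniform resolvent bound is equivalent to $T_*<\infty$ [BZw, Mi], but the method gives small times only from a bound that improves at high frequency. See the discussion in [BZh].

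Positive minimal times are known when compactness or ellipticity is lost. Huang, Wang and Wang [HWW] proved that a half line observes the Hermite Schrödinger equation exactly when $T>\pi/2$; see also [DM, Pr]. For subelliptic operators, see [BS, FL, BHT].

Our starting point is the principle behind [HWW], which builds on [RTTT]. A spectral gap, together with a lower bound for the mass of each eigenfunction on $\omega$, gives observability at some time. Both can be extracted from WKB analysis. If the gaps stay bounded, as they do for the harmonic oscillator, small times may fail. We reproduce this situation in the high spectrum of a smooth Laplacian on a surface.

### 1.3. Main results

**Theorem 1.1.** *Let $M$ be a closed connected smooth surface and let $T_0>0$. There are a $C^\infty$ Riemannian metric $g$ on $M$ and an open set $\omega\subset M$ for which the following statements are equivalent:*

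*(i) The set $\omega$ is observable at time $T$ for (1.1).*

*(ii) $T>T_0$.*

Two comments delimit the result.

- **(a₁)** On a circle, every nonempty open set is observable at any time. So dimension two is optimal.
- **(a₂)** The complement of $\omega$ consists of one closed geodesic and infinitely many thin tubes accumulating on it. We make no claim about analytic metrics or about sets with smooth boundary.

Theorem 1.1 comes from iterating a local construction. Regard $\mathcal A=\{z\in\mathbb C:1/2<|z|<\sqrt3/2\}$ as a coordinate annulus in $M$, and put
$$g_0=(1-|z|^2)|dz|^2.$$
The geodesics of $g_0$ are the energy-one orbits of the harmonic oscillator. They are centered ellipses with semi-axes $\cos\alpha$ and $\sin\alpha$. For $\pi/6<\alpha<\pi/4$, let $\mathcal A_\alpha=\{\sin\alpha\le|z|\le\cos\alpha\}$. Let $Z_\alpha$ be the compact set of unit covectors whose ellipse lies in $\mathcal A_\alpha$. If $\nu$ is a measure on $T^*M$ and $K\subset M$, we write $\nu(K)$ for the mass lying over $K$.

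**Theorem 1.2.** *There is an absolute constant $\varepsilon_1\in(0,1)$ with the following property. Let $\pi/6<\alpha_1<\alpha_2<\pi/4$ and $\varepsilon>0$, and let $g$ be a smooth metric equal to $g_0$ near $\mathcal A_{\alpha_1}$. Then there exist*

- *a finite union $\Gamma$ of closed geodesics of $g$, whose lifts lie in $Z_{\alpha_1}\setminus Z_{\alpha_2}$;*
- *compact neighborhoods $K^i\subset\mathcal A_{\alpha_1}$ of $\Gamma$, which shrink to $\Gamma$ as $i\to\infty$;*
- *smooth metrics $g^i$, equal to $g$ near $\mathcal A_{\alpha_2}$, with $g^i\to g$ in $C^\infty$,*

*such that the following statements hold.*

*(i) Let $\nu$ be a subsequential weak limit of probability measures invariant under the unit geodesic flows of $g^i$. Then $\nu(\Gamma)\le\frac23\nu(Z_{\alpha_1}\setminus Z_{\alpha_2})$.*

*(ii) Along no subsequence are there $\lambda_i\to\infty$ and unit vectors $u_i\in L^2(M,g^i)$ with*
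$$
\|(\Delta_{g^i}+\lambda_i)u_i\|\le\varepsilon_1,\qquad \|u_i\|_{L^2(M\setminus K^i)}\le\varepsilon_1 .
$$

*(iii) For each large $i$, there is a unit vector $u$ with $\int_0^{1/2}\|e^{it\Delta_{g^i}}u\|^2_{L^2(M\setminus K^i)}dt<\varepsilon$.*

It is essential that $\varepsilon_1$ does not depend on $\varepsilon$. The next notes describe the mechanism informally.

- **(b₁)** The perturbation makes the ellipses precess in one direction through $N$ strongly degenerate positions, each of which delays a wave. The resulting eigenvalues form a ladder with a gap. Each eigenfunction has the same mass at all $N$ positions, and $K^i$ covers only a third of them. A run of almost equal gaps yields a packet that needs a definite time to cross $K^i$.
- **(b₂)** The difficulty is that a slow passage becomes slower at lower frequencies, which threatens observability at every time. Here the delay is governed by diffraction and depends only weakly on frequency. Before it grows by more than an absolute factor, the wave spreads out of $K^i$.
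- **(b₃)** Averaging over a periodic flow is Weinstein's method [We], applied to observability in [MR]. Prescribing the averages is in the spirit of [Gu]. A single trap of inflection type was studied in [CM].

### 1.4. Plan of the paper

Section 2 deduces Theorem 1.1 from Theorem 1.2. Section 3 studies a lattice operator. Section 4 proves Theorem 1.2. Appendix A contains the WKB estimates.

## 2. Proof of Theorem 1.1

We use the following criterion [Mi, Theorem 5.1].

**Proposition 2.1.** *The set $\omega$ is observable at some time if and only if there is $C>0$ such that*
$$
\|u\|^2\le C\big(\|(\Delta_g+\lambda)u\|^2+\|u\|^2_{L^2(\omega)}\big)\quad\text{for all }u\in H^2(M),\ \lambda\in\mathbb R. \tag{2.1}
$$

We also use an elementary fact. A flow-invariant measure gives no mass to a hypersurface transverse to the flow. Hence its mass over a closed geodesic is carried by the two lifts of that geodesic.

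**Proof of Theorem 1.1.** Fix strictly increasing sequences $\pi/6<\alpha_j\uparrow\pi/4$, $0<\sigma_j\uparrow\sigma$ and $C_j\uparrow C<\infty$, for $j\ge1$, with $3\sigma+3/C_1<\varepsilon_1^2$. We construct metrics $g_j$, equal to $g_0$ near $\mathcal A_{\alpha_j}$, and increasing compact sets $K_j$ such that:

- **(I$_j$)** The inequality (2.1) holds for $g_j$ and $M\setminus K_j$ with constant $C_j$.
- **(II$_j$)** Every invariant probability measure of the unit geodesic flow of $g_j$ satisfies $\nu(K_j)\le\sigma_j+\frac23(1-\nu(Z_{\alpha_j}))$.

Take $K_1=\emptyset$ and any metric $g_1$ equal to $g_0$ near $\mathcal A_{\alpha_1}$. Given $(g_j,K_j)$, apply Theorem 1.2 to $g_j,\alpha_j,\alpha_{j+1}$ with $\varepsilon=1/j$. We show that $(g_{j+1},K_{j+1})=(g^i,K_j\cup K^i)$ works for every large $i$.

*Step 1. Property (II$_{j+1}$).* If it fails for infinitely many $i$, a weak limit $\nu$ of the offending measures is invariant for $g_j$ and satisfies
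$$
\nu(K_j)+\nu(\Gamma)+\tfrac23\nu(Z_{\alpha_{j+1}})\ge\sigma_{j+1}+\tfrac23 .
$$
By (II$_j$) and Theorem 1.2(i), the left side is at most $\sigma_j+\frac23$. This is a contradiction.

*Step 2. Property (I$_{j+1}$).* If it fails for infinitely many $i$, there are unit vectors $u_i$ and numbers $\lambda_i\ge-1$ with
$$
\|(\Delta_{g^i}+\lambda_i)u_i\|^2+\|u_i\|^2_{L^2(M\setminus(K_j\cup K^i))}<1/C_{j+1}.
$$
Suppose that a subsequence of $\lambda_i$ is bounded. Then a further subsequence of $u_i$ converges weakly in $H^2$ and strongly in $L^2$. As the area of $K^i$ tends to zero, the limit contradicts (I$_j$).

Therefore $\lambda_i\to\infty$. A semiclassical measure $\nu$ of $(u_i)$ is then an invariant probability measure for $g_j$ [Zw, Chapter 5]. Put $b=1-\nu(Z_{\alpha_j})$. Since $\nu(\Gamma)\le1-b$, property (II$_j$) gives
$$
1-1/C_1\le\nu(K_j)+\nu(\Gamma)\le\sigma+1-b/3 .
$$
Thus $b\le3\sigma+3/C_1$, and so $\nu(K_j)\le3\sigma+2/C_1$. Along the subsequence defining $\nu$, we get
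$$\limsup\|u_i\|^2_{L^2(M\setminus K^i)}\le3\sigma+3/C_1<\varepsilon_1^2.$$
This contradicts Theorem 1.2(ii).

*Step 3. Passage to the limit.* Theorem 1.2(iii) provides a datum $u^j\ne0$ such that
$$
\int_0^{1/2}\|e^{it\Delta_g}u^j\|^2_{L^2(M\setminus K_{j+1})}\,dt<\frac1j\|u^j\|^2 \tag{2.2}
$$
for $g=g_{j+1}$. The group depends strongly continuously on the metric, so (2.2) holds on a closed $C^\infty$ neighborhood of $g_{j+1}$. Taking $i$ large at each stage, we make $g_j$ converge in $C^\infty$ to a metric $g$ that lies in all these neighborhoods.

Let $K=\{|z|=2^{-1/2}\}\cup\bigcup_jK_j$. This set is closed, because $K_{j+1}\setminus K_j\subset\mathcal A_{\alpha_j}$ and these annuli shrink to the circle. Put $\omega=M\setminus K$.

Letting $j\to\infty$ in (I$_j$), with $u$ and $\lambda$ fixed, gives (2.1). Hence $T_*(g,\omega)<\infty$. By (2.2), $T_*(g,\omega)\ge1/2$. Finally, multiplying $g$ by a constant multiplies $T_*$ by the same constant. ∎

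## 3. Spectral gaps for a lattice operator

Let $m\ge11$ be odd, $\rho\ge0$, $d>0$ and $G(x)=x^m+\rho x$. On $\ell^2(d(\mathbb Z+a))$, $a\in\mathbb R$, consider
$$
J_a\psi(x)=\frac{2\psi(x)-\psi(x+d)-\psi(x-d)}{d^2}+G(x)\psi(x).
$$
This operator has compact resolvent. Its eigenvalues are simple, since the Wronskian of two $\ell^2$ solutions vanishes. They remain simple when the difference term is multiplied by $t\in[0,1]$.

Let $\mathcal E(a)$ be the eigenvalue that continues $G(da)$ from $t=0$ to $t=1$, and let $\psi_a$ be a real unit eigenvector. The spectrum of $J_a$ is $\{\mathcal E(a+n):n\in\mathbb Z\}$. The Hellmann–Feynman formula gives
$$
\mathcal E'(a)=d\sum_xG'(x)\psi_a(x)^2 . \tag{3.1}
$$
Put $r(E)=(1+|E|)^{1/m}$. The next lemma is proved in Appendix A.

**Lemma 3.1.** *There are absolute constants $m_0\ge11$ and $C$ such that the following holds for odd $m\ge m_0$.*

*(i) There are $c_m,d_m>0$ such that $\mathcal E'(a)\ge c_m$ for all $a\in\mathbb R$, $\rho\ge0$ and $d\le d_m$.*

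*(ii) Let $\rho=0$ and $R\ge4$. If $d\to0$ while $\mathcal E(a)$ stays bounded, then*
$$
\limsup\sum_{|x|\ge R\,r(\mathcal E(a))}\psi_a(x)^2\le CR\,(3/R)^{m/2}.
$$

The following proposition gives a gap, and a run of gaps that almost attain it.

**Proposition 3.2.** *Let $\rho=0$, let $0<\varepsilon<1$, and let $N_0$ be a power of two. There are an odd $m\ge m_0$ and $\gamma>0$ such that every sufficiently large power of two $N$ has the following properties.*

*(i) For all small $d$ and all $a_0,E\in\mathbb R$, at most one of the numbers $\mathcal E(a_0+l/N)$, $l\in\mathbb Z$, lies within $\gamma/(16Nr(E)^2)$ of $E$.*

*(ii) There are $r_*\ge1$, a function $\phi\in C_c^\infty(-5r_*,5r_*)$ of unit $L^2$ norm, a sequence $d\to0$, and intervals $I_d$ of length $2N_0/N$ on which $\mathcal E$ is uniformly bounded, such that for $a,a'\in I_d$ and a suitable sign of $\psi_a$,*
$$
\Big|\frac{Nr_*^2}{\gamma}\big(\mathcal E(a')-\mathcal E(a)\big)-N(a'-a)\Big|\le\varepsilon,\qquad\|\psi_a-\sqrt d\,\phi\|_{\ell^2}\le\varepsilon .
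$$

**Proof.** *Step 1. The gap.* Put
$$
\widetilde{\mathcal E}(a)=\int_0^{\mathcal E(a)}r(E)^2dE,\qquad\gamma(s)=\liminf_{d\to0}\ \inf_a\frac{\widetilde{\mathcal E}(a+s)-\widetilde{\mathcal E}(a)}s .
$$
Lemma 3.1(i) gives $c_m\le\gamma(s/2)\le\gamma(s)$. Testing $J_a$ on two disjoint smooth bumps shows that it has two eigenvalues in a fixed bounded interval, so $\gamma(1)<\infty$. Let $\gamma=\lim_{p\to\infty}\gamma(2^{-p})$.

For small $d$, the increments of $\widetilde{\mathcal E}$ over intervals of length $1/N$ are at least $\gamma/(2N)$. Also $r(E')^2\le2r(E)^2$ when $|E'-E|\le1$. This proves (i).

*Step 2. The run of equal gaps.* Put $s=2N_0/N$. Choose $d\to0$ and intervals $I_d$ of length $s$ that realize $\gamma(s)$ in the limit. Since $\widetilde{\mathcal E}'\ge c_mr(\mathcal E)^2$, the intervals $\mathcal E(I_d)$ have length $O(s)$ and lie in a bounded set independent of $s$. We may assume that their left endpoints converge to some $E_*$. Put $r_*=r(E_*)$.

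For each dyadic $s'$, all increments of $\widetilde{\mathcal E}$ over intervals of length $s'$ are at least $(\gamma-o(1))s'$. Apply this inside $[a,a']$ and inside its complement in $I_d$. Letting $d\to0$ and then $s'\to0$, we obtain
$$
\big|\widetilde{\mathcal E}(a')-\widetilde{\mathcal E}(a)-\gamma(a'-a)\big|\le(\gamma(s)-\gamma)s+o(1)
$$
uniformly on $I_d$. Moreover $r(\mathcal E)^2=r_*^2(1+O(s))$ there. Multiplying by $N/\gamma$ gives the first inequality in (ii) for large $N$.

*Step 3. The eigenvectors.* Suppose that $d\to0$ and $\mathcal E(a)\to E$. The equation bounds the second differences of $d^{-1/2}\psi_a$ locally in $L^2$. So a subsequence converges locally uniformly to a solution of $-\phi''+x^m\phi=E\phi$. By Lemma 3.1(ii), no mass escapes, and the limit obeys the same tail bound.

Only a one-dimensional space of solutions is square integrable at $+\infty$. Hence the limit $\phi_E$ is unique up to sign. The tail bound and the same compactness argument show that $E\mapsto\pm\phi_E$ is continuous into $L^2$.

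Choose $m$ so large that every $\phi_E$ has norm at most $\varepsilon/8$ outside $[-4r(E),4r(E)]$. Choose $\phi$ within $\varepsilon/2$ of $\phi_{E_*}$. For small $s$, uniform continuity on bounded sets of $E$ gives the second inequality. ∎

When the potential is weak on an interval, no quasimode can concentrate there.

**Lemma 3.3.** *Let $\rho=0$, $|E|\le d^{-2}$ and $100d\le R\le r(E)/6$. Then, with an absolute constant $C$,*
$$
\|v\|_{\ell^2}\le C\big(\|v\|_{\ell^2(|x|>R)}+R^2\|(J_a-E)v\|_{\ell^2}\big).
$$

**Proof.** Rescale $x$ by $R$, and weight the $\ell^2$ norms by the new mesh $d'=d/R$. The energy becomes $E'=R^2E$, with $|E'|d'^2\le1$. The new potential $V$ is monotone. Since $R^2\le1+|E'|$, it satisfies $|V|\le2^{1-m}(1+|E'|)$ on $[-3,3]$. Let $f=R^2(J_a-E)v$, and let $\nabla$ denote the forward difference quotient.

If $E'\le-1$, then $V-E'\ge1/2$ on $[-3,3]$. We conclude by pairing the equation with $\kappa^2v$, where $\kappa\in C_c^\infty(-2,2)$ equals $1$ on $[-3/2,3/2]$.

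If $E'\ge-1$, put $Y=((1+|E'|)^{1/2}v,\nabla v)$. The transfer matrices of the homogeneous equation, acting on $Y$, are bounded on $[-3,3]$ by an absolute constant. For $|E'|\le1$ this is Gronwall's lemma. For $E'\ge1$, the quantity
$$
|\nabla v(x)|^2+(E'-V(x))\operatorname{Re}\big(v(x)\overline{v(x+d')}\big)
$$
is comparable to $|Y|^2$. At each step it changes by a factor $1+O(|V(x+d')-V(x)|/E')$, and these errors have bounded sum.

Duhamel's formula now gives $\|Y\|_{[-1,1]}\le C(\|Y\|_{[3/2,5/2]}+\|f\|)$. Pairing the equation with a cutoff of $v$ gives
$$\|Y\|_{[3/2,5/2]}\le C\big((1+|E'|)^{1/2}\|v\|_{(1,3)}+\|f\|\big).$$
The lemma follows. ∎

## 4. Proof of Theorem 1.2

### 4.1. Preliminaries

Identify $T^*\mathbb R^2$ with pairs $(z,\zeta)$ of complex numbers. Fix $\alpha\in(\alpha_1,\alpha_2)$, put $\varkappa=\cos2\alpha$, and define
$$
p_0=|z|^2+|\zeta|^2,\quad L=\operatorname{Im}(\bar z\zeta),\quad\eta=\tfrac12(L-\sin\alpha\cos\alpha),\quad y=\arg(z^2+\zeta^2).
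$$
The flow of $p_0$ is $\pi$-periodic, and $\langle a\rangle$ denotes the average of $a$ along it. A positively oriented noncircular orbit projects to $e^{iy/2}(A\cos t+iB\sin t)$, where $A>B>0$ and $(A\pm B)^2=p_0\pm2L$. The functions $p_0,\eta,y$ are coordinates on the space of these orbits. With $\{a,b\}=H_ab$, we have $\{\eta,y\}=1$.

Put $\mathcal W_t=\{|p_0-1|\le t\tau_0,\ |\eta|\le t\tau_0\}$. Choose $\tau_0<1$ so small that the orbits in $\mathcal W_2$ are positively oriented, noncircular, disjoint from $Z_{\alpha_2}$, and lie over the interior of $\mathcal A_{\alpha_1}$.

All cutoffs take values in $[0,1]$. Fix a cutoff $\tilde\chi(p_0,\eta)$ supported in $\mathcal W_2$ and equal to $1$ on $\mathcal W_1$. Fix a cutoff $\chi_0(z)$ supported where $g=g_0$ and equal to $1$ near $\mathcal A_{\alpha_1}$.

Let $\Gamma_y$ be the ellipse with $p_0=1$, $\eta=0$ and angle $y$. For a union $\Gamma$ of such ellipses, $\Gamma[w]$ denotes its closed Euclidean $(w/\varkappa)$-neighborhood.

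We write $\operatorname{Op}$ for the semiclassical Weyl quantization, and set $H_0=\operatorname{Op}(p_0)$ and $\hat\eta=\operatorname{Op}(\eta)$. We use the standard calculus [Zw, Chapters 4, 11, 14], including these facts.

- **(F₁)** For symbols with bounded derivatives, $\operatorname{Op}(a)\operatorname{Op}(b)=\operatorname{Op}(ab+\frac h{2i}\{a,b\})+O(h^2)$ and $\frac ih[\operatorname{Op}(a),\operatorname{Op}(b)]=\operatorname{Op}(\{a,b\})+O(h^2)$. The commutator formula and Egorov's theorem are exact for quadratic $a$.
- **(F₂)** For symbols with $|\partial^ka|\le C_kw^{-k}$, where $h\le w^2$, products and the sharp Gårding inequality hold with errors $O(h/w^2)$. This follows by rescaling.
- **(F₃)** If $a\in C_c^\infty$ and $\theta=\theta(z)$ is Lipschitz, then $\|[\operatorname{Op}(a),\theta]\|\le C_ah\|\nabla\theta\|_\infty$, by Schur's test.
- **(F₄)** Let $a$ be real and either quadratic or in $C_c^\infty$. For $\kappa\in C_c^\infty(\mathbb R)$ and $h\le w^2$,
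$$\operatorname{Op}(\tilde\chi)\,\kappa(\operatorname{Op}(a)/w)=\operatorname{Op}(\tilde\chi\,\kappa(a/w))+O(h/w^2).$$
To see this, differentiate $\operatorname{Op}(\tilde\chi e^{ita/w})e^{-it\operatorname{Op}(a)/w}$ in $t$ and use Fourier inversion.

We also need a theorem of Burq and Zuily [BZu, Theorem 1.1]. On a closed surface, for $0<s<1$ and small $h$, the $L^2$ norm of $v$ on the $sh^{1/2}$-neighborhood of a fixed smooth curve is at most $Cs^{1/2}(\|v\|+h^{-1}\|(h^2\Delta_g+1)v\|)$. Applied to $\chi_0v$, this gives
$$
\|v\|^2_{L^2(\Gamma_y[w])}\le Cwh^{-1/2}\big(\|v\|^2+h^{-2}\|(H_0-1)v\|^2\big) \tag{4.1}
$$
for functions $v$ on $\mathbb R^2$. By rotation invariance, $C$ is independent of $y$.

**Lemma 4.1.** *There is an absolute constant $\Lambda\ge1$ such that, for each finite union $\Gamma$ of ellipses $\Gamma_y$ and all small $w$, the following holds for orbits in $\mathcal W_2$ with $|p_0-1|\le w$.*

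*(i) If $|\eta|\le6w$ and $|y-y_0|\le w$, then the orbit lies over $\Gamma_{y_0}[50w]$.*

*(ii) If the orbit spends at least half its period over $\Gamma[200w]$, then $|\eta|\le\Lambda w$.*

**Proof.** Part (i) follows from $(A\pm B)^2=p_0\pm2L$ and $\varkappa/\sqrt2\le\cos\alpha-\sin\alpha\le\varkappa$.

For (ii), write each of the $k$ ellipses in $\Gamma$ as $\{Q=1\}$, with $Q$ a quadratic form. Along an orbit, $Q-1$ is a trigonometric polynomial of degree two. If it is $O(w/\varkappa)$ on a fixed fraction of the period, the Remez inequality shows that it is $O(w/\varkappa)$ throughout.

For small $w$, the orbit can therefore spend a fraction $1/(6k)$ of its period near at most one of the ellipses. It then spends a third of its period near that one. Hence $|A-\cos\alpha|+|B-\sin\alpha|\le Cw/\varkappa$, with $C$ absolute. Now use $2L=p_0-(A-B)^2$. ∎

The next lemma realizes a prescribed slow Hamiltonian by a potential.

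**Lemma 4.2.** *Let $D\in\mathbb N$. Let $F=F_\delta(p_0,\eta,y)$ be real, bounded in $C_c^\infty$, and a trigonometric polynomial of bounded degree in $y$. Then there are real families $q$, bounded in $C_c^\infty(\{\cos\alpha_2<|z|<\cos\alpha_1\})$, and $Y,b$, bounded in $C_c^\infty(\mathbb R^4)$, such that $\Phi=\exp(\delta^2H_Y)$ satisfies*
$$
p^\flat:=\frac{(p_0-1+\delta^2q)\circ\Phi}{1+\delta^2b}=p_0-1+\delta^2F+O(\delta^{2D})\quad\text{in }C^\infty(\mathcal W_1). \tag{4.2}
$$

**Proof.** *Step 1. Averages can be prescribed on $\mathcal W_2\cap\{p_0=1\}$.* Put $x=A^2-B^2$ and $s=2|z|^2-1$, so that $s=x\cos2t$ along the orbit. Let $q=Q(s)(z/|z|)^{2k}$, with $Q$ supported in $s>s_2:=\cos2\alpha_2$. Then
$$
\langle q\rangle=\frac{e^{iky}}\pi\int_{s_2}^xT_{|k|}\Big(\frac{x+s/x}{1+s}\Big)\frac{Q(s)\,ds}{\sqrt{x^2-s^2}},
$$
where $T_{|k|}$ is the Chebyshev polynomial.

The kernel is $(x-s)^{-1/2}$ times a smooth function that does not vanish on the diagonal. A half-integration followed by a differentiation gives a Volterra equation of the second kind with smooth kernel. Thus every smooth right side vanishing near $s_2$ has a smooth solution $Q$ vanishing near $s_2$, and the solution operator is continuous in $C^\infty$. Cutting $Q$ off just below $\cos2\alpha_1$ does not change the averages in question. By linearity, we can prescribe any trigonometric polynomial in $y$ with smooth coefficients.

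*Step 2. Induction.* Start with $q=Y=b=0$, and consider
$$
\sum_{l<D}\frac{\delta^{2l}}{l!}H_Y^l(p_0-1+\delta^2q)-(1+\delta^2b)(p_0-1+\delta^2F).
$$
Suppose that this equals $\delta^{2k}R$ near $\mathcal W_1$, where $R$ is bounded in $C^\infty$ and has boundedly many harmonics under rotations. Initially this holds with $k=1$. Adding $\delta^{2k-2}(q',Y',b')$ to $(q,Y,b)$ replaces $R$ by
$$R+q'-H_{p_0}Y'-b'(p_0-1)+O(\delta^2).$$

By Step 1, choose $q'$ with $\langle R+q'\rangle=0$ on $p_0=1$. Put $b'=\langle R+q'\rangle/(p_0-1)$. Solve $H_{p_0}Y'=R+q'-\langle R+q'\rangle$ by integration along the periodic flow. Finally, multiply $Y'$ and $b'$ by a cutoff in $(p_0,\eta)$, shrinking the neighborhood of $\mathcal W_1$ slightly. This increases $k$ by one. Once $k=D$, Taylor's formula gives (4.2). ∎

### 4.2. The construction

Steps 3 and 5 of Subsection 4.4 specify two constants $C_\star$ and $W$. They depend only on the data fixed in Subsection 4.1.

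Choose a power of two $N_0\ge\varepsilon^{-2}$. Take $m,\gamma,N$ from Proposition 3.2, with $N>2N_0$ so large that $\beta=N/\gamma$ satisfies
$$
\beta\ge4\Lambda^2W^2,\qquad10\beta/N^2\le(\tau_0/4)^m. \tag{4.3}
$$
For $h>0$, put
$$\ell=(\beta h^2)^{1/(m+2)},\qquad d=Nh/\ell.$$
The sequence $d\to0$ of Proposition 3.2(ii) corresponds to a sequence $h_i\to0$. Put $\delta=\delta_i=r_*\ell(h_i)$, so that $h_i\asymp\delta^{(m+2)/2}$. Choose integers $n_i$ and numbers $c_i\to0$ with $2h_i(n_i+1)+\delta^2c_i=1$. Define
$$
F=\tilde\chi\cdot\big(\eta^m+\delta^{2m+4}\eta+\beta N^{-2}(2-2\cos Ny)+c_i\big).
$$
Apply Lemma 4.2, with $D\ge m+3$ large in terms of $m$, and set
$$
g^i=g-\delta^2q\,|dz|^2,\qquad\Gamma=\bigcup_{y\in\frac{2\pi}N\mathbb Z,\ |y|\le\pi/3}\Gamma_y,\qquad K^i=\Gamma[100\delta].
$$
Let $\Gamma^+$ be the union of the positively oriented lifts of these ellipses.

From now on $i\to\infty$, and $h\to0$ is arbitrary unless stated otherwise. Terms $O(\cdot)$ and $o(1)$ may depend on all the fixed parameters. Norms of functions on $\mathbb R^2$ are Euclidean.

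**Quantum normal form.** On $\operatorname{supp}\chi_0$, the conformal factor $\varpi=1-|z|^2-\delta^2q$ lies in $(1/4,3/4)$, and
$$
h^2\varpi\,(-\Delta_{g^i}-h^{-2})=P:=H_0-1+\delta^2q .
$$
Put $\mathcal T=e^{-i\delta^2\operatorname{Op}(Y)/h}\operatorname{Op}((1+\delta^2b)^{-1/2})$. By (F₁) and Egorov's theorem,
$$
\mathcal T^*P\,\mathcal T=\operatorname{Op}(p^\flat)+O(\delta^2h^2). \tag{4.4}
$$
The operator $\mathcal T$ is unitary up to $O(\delta^2)$, and it preserves semiclassical measures. By (F₃), it commutes up to $O(\delta)$ with any cutoff $\theta(z)$ satisfying $|\nabla\theta|=O(1/\delta)$.

**Reduction to the lattice.** Put $P^\sharp=H_0-1+\delta^2\operatorname{Op}(F)$. This operator commutes with $H_0$. Let $\Psi_{n,k}$ be the joint eigenbasis of $H_0$ and $\hat\eta$, with eigenvalues $2h(n+1)$ and $\eta_{n,k}=\eta_{n,0}+hk$.

Let $\mathcal H$ be the span of the $\Psi_{n,k}$ with $|2h(n+1)-1|\le\tau_0/2$ and $|\eta_{n,k}|\le\tau_0/2$. Symbols vanishing on $\mathcal W_1$ act on $\mathcal H$ as $O(h^\infty)$. Functions microlocalized in $\mathcal W_{1/4}$ lie in $\mathcal H$ up to $O(h^\infty)$.

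The operator $U=\operatorname{Op}(\tilde\chi e^{iy})$ preserves $n$ and raises $k$ by one. By (F₁), the following hold on $\mathcal H$ up to $O(h^2)$:
$$U^*U=I,\qquad \operatorname{Op}(\tilde\chi e^{iNy})=U^N,\qquad \operatorname{Op}(\tilde\chi\eta^m)=\hat\eta^m.$$
With suitable phases of $\Psi_{n,k}$, we therefore have $U=S+O(h^2)$ on $\mathcal H$, where $S$ is the shift in $k$.

For $v\in\mathcal H$, regard its $n$-th block $v_n$ as a function of $x=\eta_{n,k}/\ell$, extended by zero to a full lattice of mesh $d/N$. That lattice splits into $N$ lattices of mesh $d$, and $S$ permutes them cyclically. Let $J$ be the direct sum of the corresponding operators $J_a$. Then, for certain real numbers $E_n$,
$$
h^{-2}P^\sharp v=(f_n)_n+O(\delta^2)\|v\|,\qquad f_n=\beta\delta^2\ell^{-2}(J-E_n)v_n . \tag{4.5}
$$
Here $\rho=\delta^{2m+4}\ell^{1-m}$. If $h\ge\delta^{m+2}$, the term containing $\rho$ is absorbed in the error, and we take $\rho=0$.

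**An escape function.** On $\mathcal W_1$, let $\chi$ be the product of fixed cutoffs to $|F|<\beta/(2N^2)$ and to $|p_0-1|<\tau_0/4$, equal to $1$ near $F=0$, $p_0=1$. Extend it by zero. By (4.3), $\operatorname{supp}\chi\subset\mathcal W_{1/4}$. Also $\chi=1$ near $\Gamma^+$, and $\chi$ Poisson commutes with $F$ and $p_0$.

On $\mathcal W_1$ we have $\partial_\eta F\ge\delta^{2m+4}$. Integrating along the level curves of $F$, put
$$
X=\chi^2\int_0^y\frac{\cos y'}{\partial_\eta F}\,dy' .
$$
The denominator is $2\pi/N$-periodic in $y'$, so $X$ is single valued. It satisfies $\{p_0,X\}=0$ and $\{F,X\}=\chi^2\cos y$. Implicit differentiation gives $\|X\|_{C^k}=O(\delta^{-(2m+4)(2k+1)})$.

Let $k_0$ be an absolute number of derivatives sufficient for the remainder estimates in (F₁). We take $D$ so large that $\delta^{D-1}\|X\|_{C^{k_0}}=o(\delta^2)$. Then (4.2) gives
$$
\{p^\flat,X\}=\delta^2\chi^2\cos y+o(\delta^2), \tag{4.6}
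$$
both uniformly and after quantization.

### 4.3. Proof of (i)

Over $\mathcal A_{\alpha_1}$, the unit cosphere bundle of $g^i$ is $\{p_0+\delta^2q=1\}$. The geodesic field on it is a constant multiple of $\varpi^{-1}H_{p_0+\delta^2q}$. Test invariance on $\delta^{-2}X\circ\Phi^{-1}$ and use (4.6). In the limit,
$$\int(1-|z|^2)^{-1}\chi^2\cos y\,d\nu=0,$$
where $\chi$ now denotes the limiting cutoff.

The arclength mean of $(1-|z|^2)^{-1}$ equals $2$ on every closed geodesic of $g_0$. Since $\nu$ is invariant, $\int\chi^2\cos y\,d\nu=0$. As $\cos y\ge1/2$ on $\Gamma^+$, we obtain
$$\nu(\Gamma^+)\le\tfrac23\int\chi^2d\nu.$$
Adding the same inequality for the reversed orientation proves (i).

### 4.4. Proof of (ii)

Suppose that such a sequence $u=u_i$ exists, and put $h=\lambda_i^{-1/2}$. We pass to subsequences freely.

*Step 1. Localization.* We have $(H_0-1)\chi_0u=O(h+\delta^2)$. If $h\ge\delta^{3/2}$, then (4.1) gives $\|u\|_{L^2(K^i)}\to0$, which is impossible. So we assume $h\le\delta^{3/2}$.

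Let $\mu$ be a Euclidean semiclassical measure of $\chi_0u$. It is locally invariant under the flow of $p_0$ where $\chi_0=1$. For small $\varepsilon_1$, its mass over $\Gamma$ is at least $1$, and its remaining mass is at most $4\varepsilon_1^2$. Replacing $u$ by $\bar u$ if necessary, we have $\mu(\Gamma^+)\ge1/2$.

Put $u^\flat=\mathcal T^{-1}\chi_0u$ and $v=\operatorname{Op}(\chi)u^\flat$. The measure of $v$ is $\chi^2\mu$. Hence, for small $\varepsilon_1$ and large $i$,
$$
\tfrac12-o(1)\le\|v\|^2\le4+o(1),\qquad\operatorname{Re}(Uv,v)\ge\tfrac15 . \tag{4.7}
$$

The commutator $[P,\chi_0]u$ is $O(h)$ and is supported away from $\mathcal A_{\alpha_1}$. So (4.4) gives $\operatorname{Op}(p^\flat)u^\flat=O(h)$ and
$$
\|\operatorname{Op}(\tilde\chi)\operatorname{Op}(p^\flat)u^\flat\|\le(\varepsilon_1+o(1))h^2 . \tag{4.8}
$$
Since $[P^\sharp,\operatorname{Op}(\chi)]=O(\delta^2h^3)$, it follows from (4.2) that
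$$
\|P^\sharp v\|\le(\varepsilon_1+o(1))h^2\qquad\text{if }h\ge\delta^{D-1}. \tag{4.9}
$$

For $w\ge\delta$, let $\theta_w(z)$ be a cutoff that vanishes on $\Gamma[100w]$ and equals $1$ outside $\Gamma[200w]$. Mollifying an indicator function, we arrange $|\partial^k\theta_w|\le C_kw^{-k}$ with absolute $C_k$. By (F₃),
$$
\|\theta_wv\|\le2\varepsilon_1+o(1). \tag{4.10}
$$

*Step 2. The range $h\le\delta^{D-1}$.* By (4.8) and the choice of $D$,
$$
h^{-1}\big([\operatorname{Op}(p^\flat),\operatorname{Op}(X)]u^\flat,u^\flat\big)=O(h\|X\|_{C^{k_0}})=o(\delta^2).
$$
Together with (F₁) and (4.6), this gives $\int\chi^2\cos y\,d\mu=0$, contrary to (4.7).

*Step 3. The range $C_\star\delta^2\le h\le\delta^{3/2}$, where $C_\star\ge1$.* Since $|F|\le1/2$ on $\operatorname{supp}\chi$, (4.9) gives $\|(H_0-1)v\|\le3h$.

For each ellipse $\Gamma_y\subset\Gamma$, choose a flow-invariant cutoff $a_y$ equal to $1$ near its positive lift. Take these cutoffs with disjoint supports. Each $\operatorname{Op}(a_y)$ commutes with $H_0$, and the measure of $(1-\operatorname{Op}(a_y))v$ has no mass over $\Gamma_y$. Apply (4.1) to each $\operatorname{Op}(a_y)v$ and sum, using $\sum a_y^2\le1$. We obtain
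$$
\|v\|^2_{L^2(\Gamma[200\delta])}\le C\delta h^{-1/2}+o(1),
$$
with $C$ independent of $m$ and $N$. Fix $C_\star$ so that $CC_\star^{-1/2}\le1/10$. For small $\varepsilon_1$, this contradicts (4.7) and (4.10).

*Step 4. The range $\delta^{D-1}\le h\le\delta^{m+2}$.* Each eigenvector $\psi_a$ lives on one sublattice, so $(S\psi_a,\psi_a)=0$. Hence, if $J$ has at most one eigenvalue within distance $s$ of $E_n$, then
$$
|(Sv_n,v_n)|\le2s^{-1}\|(J-E_n)v_n\|\,\|v_n\| . \tag{4.11}
$$
By Lemma 3.1(i), we may take $s=c_m/(3N)$. In the present range $\ell=O(\delta^2)$. Thus (4.5) and (4.9) give $(Sv,v)=O(\delta^2)$, contrary to (4.7).

*Step 5. The range $\delta^{m+2}\le h\le C_\star\delta^2$.* Put $w=\delta$ if $h\le\delta^3$, and $w=W\delta$ otherwise. We first show that $v$ is concentrated where $|\hat\eta|\le2\Lambda w$.

By (4.9),
$$e^{-it(H_0-1)/h}v=e^{it\delta^2\operatorname{Op}(F)/h}v+O(h),\qquad0\le t\le\pi.$$
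By (F₃), the last propagator commutes with $\theta_w$ up to $O(\delta)$. Using (4.10) and averaging in $t$, we get
$$
(\operatorname{Op}(\langle\theta_w^2\rangle)v,v)\le4\varepsilon_1^2+o(1).
$$
Let $\kappa\in C_c^\infty(-2,2)$ be a cutoff equal to $1$ on $[-1,1]$. Lemma 4.1(ii) gives
$$
2\langle\theta_w^2\rangle\ge\tilde\chi\;\kappa\big(2(p_0-1)/w\big)\big(1-\kappa(\eta/(\Lambda w))\big).
$$
Moreover $\|(H_0-1)v\|=O(\delta^2)=o(w)$. Therefore (F₂) and (F₄) yield
$$
\|\mathbf 1_{|\hat\eta|>2\Lambda w}\,v\|^2\le8\varepsilon_1^2+Ch/w^2+o(1)\le9\varepsilon_1^2+o(1). \tag{4.12}
$$
The constant $C$ is independent of $m,N,W$. We fix $W$, with $W^2\ge C_\star$, so that $CC_\star/W^2\le\varepsilon_1^2$.

Now put $R=2\Lambda w/\ell$ and note that $d/R\to0$. We divide the blocks into three classes.

**Blocks with $|E_n|>d^{-2}$.** Let $v'$ be their sum. The projection onto these blocks commutes with $\operatorname{Op}(\chi)$, and $d^2J=\beta^{-1}N^2\operatorname{Op}(F)+o(1)$ on $\mathcal H$. The support of $\chi$ gives $\|d^2Jv'\|\le\frac12\|v'\|+o(1)$. On the other hand, $(d^2(J-E_n)v_n)_n$ has norm $O(h^2/\delta^2)=o(1)$. Hence $\|v'\|=o(1)$.

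**Other blocks with $r(E_n)\ge6R$.** Lemma 3.3, (4.3) and (4.5) give
$$
\|v_n\|\le C\big(\|\mathbf 1_{|\hat\eta|>2\Lambda w}v_n\|+\|f_n\|\big),
$$
with $C$ absolute.

**The remaining blocks.** These satisfy $\ell\,r(E_n)<12\Lambda w$. They do not occur when $h>\delta^3$, because then $\ell/\delta\to\infty$. So $w=\delta$. Proposition 3.2(i), (4.11) and $\beta=N/\gamma$ give
$$
|(Sv_n,v_n)|\le32\big(\ell\,r(E_n)/\delta\big)^2\|f_n\|\|v_n\|\le32(12\Lambda)^2\|f_n\|\|v_n\| .
$$

Summing over the three classes and using (4.9) and (4.12), we obtain $|(Uv,v)|\le C\varepsilon_1+o(1)$ with an absolute constant $C$. For a sufficiently small absolute $\varepsilon_1$, this contradicts (4.7). All ranges of $h$ are now excluded, and (ii) is proved.

### 4.5. Proof of (iii)

Take $h=h_i$ and $n=n_i$. Then $E_n=0$ in (4.5).

*Step 1. A ladder of quasimodes.* Choose $a_l=a_1+(l-1)/N\in I_d$, $1\le l\le N_0$, so that the sets $d(\mathbb Z+a_l)$ are sublattices of this block. By (4.3), $d^2|x^m-\mathcal E(a_l)|\ge9$ when $|\ell x|\ge\tau_0/4$. There $\psi_{a_l}$ decays by a fixed factor at each lattice step.

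Truncating $\psi_{a_l}$ at $|\ell x|=\tau_0/2$ therefore gives $v_l\in\mathcal H$ with
$$
P^\sharp v_l=h^2\sigma_lv_l+o(h^2),\qquad\sigma_l=\beta r_*^2\mathcal E(a_l)=O(1).
$$
By Proposition 3.2(ii), $|\sigma_l-\sigma_1-(l-1)|\le\varepsilon$. By (4.2) and (4.4), $(P-h^2\sigma_l)\mathcal Tv_l=o(h^2)$.

Put $s_l^2=1+h^2\sigma_l$ and $u_l(z)=\chi_0(z)(\mathcal Tv_l)(s_lz)$. Since $\mathcal Tv_l$ is microlocalized in $\mathcal W_1$, we have $u_l=\mathcal Tv_l+o(1)$ and $-h^2\Delta u_l=s_l^4\varpi u_l+o(h^2)$. Hence
$$(\Delta_{g^i}+h^{-2}+2\sigma_l)u_l=o(1).$$

Let $u(t)$ be the solution with datum $N_0^{-1/2}\sum_lu_l$. Its norm on $M$ is at least $1/2-o(1)$. Let $\phi_l\in\mathcal H$ have coefficients $\sqrt d\,\phi(x)$ on $d(\mathbb Z+a_l)$, and zero elsewhere. Vectors on different sublattices are orthogonal. By Duhamel's formula and Proposition 3.2(ii), for $|t|\le1/4$ the solution equals
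$$
\mathcal Tv^0(t),\qquad v^0(t)=N_0^{-1/2}\sum_{l=1}^{N_0}e^{-2itl}\phi_l,
$$
up to a scalar phase and an error of norm at most $C\varepsilon+o(1)$. In this subsection, $C$ is absolute.

*Step 2. Location of the packet.* Fix $|t|\le1/4$. Since $S\phi_l=\phi_{l+1}+o(1)$ for $l<N_0$,
$$\|(U-e^{2it})v^0\|^2\le2/N_0+o(1).$$
Thus any semiclassical measure of $v^0$ has mass at most $C\varepsilon^2$ in $|y|\ge3/4$.

The vector $v^0$ is spectrally supported in $|\hat\eta|\le5\delta$ and $|H_0-1|=O(\delta^2)$. Since $\phi$ is smooth,
$$
\|\operatorname{Op}(\tilde\chi(2-2\cos Ny))v^0\|=O(d^2+h^2)=o(\delta^3).
$$
As $m\ge11$, we have $h=o(\delta^6)$. So (F₂) and (F₄) give $\|v^0-\operatorname{Op}(a)v^0\|\le C\varepsilon+o(1)$, where $a$ is a product of cutoffs to
$$
|p_0-1|\le\delta,\qquad|\eta|\le6\delta,\qquad2-2\cos Ny\le\delta^3,\qquad|y|\le1 .
$$
By Lemma 4.1(i), the support of $a$ lies over $\Gamma[50\delta]$.

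Take a cutoff $\theta(z)$ at scale $\delta$ that vanishes there and equals $1$ outside $K^i$. Then $\theta\operatorname{Op}(a)=o(1)$ and $[\theta,\mathcal T]=O(\delta)$. Consequently,
$$\|u(t)\|_{L^2(M\setminus K^i)}\le C\varepsilon+o(1).$$
Integrate in $t$ by dominated convergence, normalize, and translate time by $1/4$. The observation integral is at most $C\varepsilon^2+o(1)$. As we may assume $\varepsilon$ small, this proves (iii) and completes the proof of Theorem 1.2. ∎

## Appendix A. Discrete WKB estimates: proof of Lemma 3.1

Write $E=\mathcal E(a)$ and $\psi=\psi_a$. Throughout, $d$ is small in terms of $m$. Constants $C$ are absolute, and constants $C_m$ depend only on $m$.

If $\rho\ge1/d$, then (3.1) gives $\mathcal E'\ge1$. If $\rho\le1/d$ and $|E|\ge8d^{-2}$, then $\|(G-E)\psi\|\le4d^{-2}$ places at least half the mass where $|G|\ge2d^{-2}$. There $|x|^m\ge d^{-2}$, so again $\mathcal E'\ge1$. We may therefore assume $\rho\le1/d$ and $|E|\le8d^{-2}$.

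*Step 1. The two turning points.* Define $x_0,x_1$ by $G(x_0)=E$ and $G(x_1)=E-4d^{-2}$. At $x_0$, use the variable $s=x_0-x$ and put $Q=E-G$. At $x_1$, use $s=x-x_1$, put $Q=G-G(x_1)$, and reverse the sign of $\psi$ at every second lattice point. In both cases
$$
\psi(s+d)+\psi(s-d)=(2-d^2Q(s))\psi(s),
$$
where $Q$ is an increasing polynomial of degree $m$, with $Q(0)=0$ and $|Q(s)|\ge2^{1-m}|s|^m$.

Define $s_*$ by $d^2Q(s_*)=2$. The two regions $s\le s_*$ cover the lattice and have a common endpoint. Let $I$ be the sum of $\psi^2$ at two consecutive lattice points enclosing that endpoint.

Let $s_1$ be the first lattice point with $s^2Q(s)\ge1$. Since $Q'\le C_md^{-2}$ on $[0,s_*+2d]$, we have $C_m^{-1}d^{2/3}\le s_1\le3$. Markov's inequality on $[0,s]$ gives
$$
|Q'(s)|\le2m^2Q(s)/s,\qquad|Q''(s)|\le4m^4Q(s)/s^2 . \tag{A.1}
$$

*Step 2. An almost conserved amplitude.* For $s_1\le s\le s_*+2d$, define $\theta\in(0,2\pi/3)$ by $2\cos\theta=2-d^2Q$. Then $\theta\asymp d\sqrt Q$. Put
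$$
Z=\sqrt{\sin\theta}\,\psi(s)+i\,\frac{\psi(s+d)-\psi(s-d)}{2\sqrt{\sin\theta}},\qquad\Omega=\frac{Z^2}{|Z|^2}.
$$
Consider the real-linear map $\mathcal P(\theta)Z=(\operatorname{Re}Z,\operatorname{Re}(e^{-i\theta}Z))/\sqrt{\sin\theta}$. With the subscript $+$ denoting values at $s+d$, we have
$$
(\psi,\psi_+)=\mathcal P(\theta)Z=\mathcal P(\theta_+)(e^{i\theta_+}Z_+),\qquad
\mathcal P^{-1}\mathcal P'=\begin{pmatrix}-\frac12\cot\theta&0\\-1&\frac12\cot\theta\end{pmatrix}.
$$
By (A.1), the number $\epsilon=(\theta_+-\theta)/\theta\le Cm^2d/s$ is small. Taylor's formula gives, with absolute constants,
$$
\log\frac{|Z_+|}{|Z|}=\frac{\theta_+-\theta}2\operatorname{Re}\big((\cot\theta-i)\Omega\big)+O(\epsilon^2),\qquad
\Omega=\frac{\Omega_+-\Omega+O(\epsilon)}{e^{-2i\theta}-1}. \tag{A.2}
$$

Insert the second formula in the first and sum by parts. By (A.1), the coefficient $b=(\theta_+-\theta)(\cot\theta-i)/(e^{-2i\theta}-1)$ satisfies
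$$
|b|\le\frac{Cm^2}{s\sqrt Q},\qquad|b_+-b|+|b|\epsilon+\epsilon^2\le\frac{Cm^4d}{s^2\sqrt Q}.
$$
Near $s_*$ we have $|Z|^2\asymp I$. Since $Q$ is increasing, we conclude that
$$
\Big|\log\frac{|Z(s)|^2}I\Big|\le C+\frac{Cm^4}{s\sqrt{Q(s)}},\qquad s_1\le s\le s_* . \tag{A.3}
$$

*Step 3. The mass of each region.* By (A.3), $\psi^2\le C_mI/(d\sqrt Q)$ on $[s_1,s_*]$. On $[0,s_1]$ we have $Q\le Cs_1^{-2}$. Gronwall's lemma, started at $s_1$, gives $\psi^2\le C_mIs_1/d$ there.

For $s\le0$, the decaying solution has constant sign and $|\psi|$ is convex. So the same bound holds there. Since $Q\le-2$ for $s\le-2$, the solution also decays exponentially there, at an absolute rate. Finally, $Q^{-1/2}\le\min(s_1,C_ms^{-m/2})$ for $s\ge s_1$. Summing these bounds gives
$$
\sum_{s\le s_*}\psi^2\le C_m\,I\,d^{-2}s_1^{1/2}. \tag{A.4}
$$
Adding the two regions, we get $Id^{-2}\ge C_m^{-1}$.

*Step 4. Proof of (i).* The Turán determinant $\mathcal D(s)=\psi(s)^2-\psi(s-d)\psi(s+d)$ tends to zero at $-\infty$. Near $s_*$, it equals $|Z|^2\sin\theta\asymp I$. The equation gives
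$$\mathcal D_+-\mathcal D=d^2(Q_+-Q)\psi\psi_+.$$
We have $G'(x')\le C_m(G'(x)+d^{m-1})$ for $|x'-x|\le d$. Summation and (3.1) therefore yield $I\le C_md^2(\mathcal E'(a)+d^m)$. Together with Step 3, this proves (i).

*Step 5. Proof of (ii).* Put $r=r(E)$, so that $r\ge\max(1,|x_0|)$. In the region attached to $x_0$, the points $x\le-2r$ satisfy $s\ge1$ and $Q\asymp|x|^m\ge2^m$. For $m\ge m_0$, (A.3) gives $|Z|^2\asymp I$ there, with absolute constants.

Summing the second formula of (A.2) by parts over $-3r\le x\le-2r$ gives $|\sum\Omega|\le C2^{-m/2}/d$. Since $\psi^2=|Z|^2(1+\operatorname{Re}\Omega)/(2\sin\theta)$, we obtain
$$
1\ge\sum_{-3r\le x\le-2r}\psi^2\ge C^{-1}Id^{-2}\,r\,(3r)^{-m/2}.
$$
In particular, $Id^{-2}$ is bounded. The mass of this region in $x\le-Rr$ is at most
$$CId^{-2}(Rr)^{1-m/2}\le CR(3/R)^{m/2}.$$

In the region attached to $x_1$, we have $s_1\to0$ because $|x_1|\to\infty$. By (A.4), the mass of that region tends to zero.

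For $x\ge2r$, we have $G-E\ge2^{m-1}$. Comparison with the constant-coefficient recurrence bounds the mass in $x\ge Rr$ by $C\exp(-2^{(m-1)/2}(R-2))$. This is at most $CR(3/R)^{m/2}$, and (ii) follows. ∎
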